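# Mumford's regularity bound holds for all projective toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a nondegenerate projective toric variety of dimension $d$ and degree $e$, not assumed normal. We prove that $\operatorname{reg} I_X\le (d+1)(e-2)+2$. This is Mumford's bound for smooth varieties, which fails for singular varieties in general. We also prove $\operatorname{reg} I_X<2e^2$; the best previous bound in terms of the degree alone was $e^e(e-1)$. As an application, the size and the structure of iterated sumsets in $\mathbb Z^d$ stabilize after a number of steps linear in the volume. The proofs combine bouquet decompositions with a Cayley–Hamilton identity whose coefficients are all positive.

## 1. Introduction

Let $\Bbbk$ be any field. Let $L\subset\mathbb Z^n$ be a lattice of rank $c\ge1$ whose elements have coordinate sum zero, and put
$$I_L=(x^{u^+}-x^{u^-}:u\in L)\subset\Bbbk[x_1,\dots,x_n],\qquad R=\Bbbk[x]/I_L .$$
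Write $r=d+1=n-c$ for the dimension of $R$, and $e$ for its multiplicity. The ideal is *toric* if $\mathbb Z^n/L$ is torsion-free. It then defines a projective toric variety of dimension $d$, codimension $c$ and degree $e$. It is *nondegenerate* if it contains no linear form.

### The problem and previous results

For smooth varieties in characteristic zero, Mumford proved $\operatorname{reg} I\le(d+1)(e-2)+2$ [BM]. Eisenbud and Goto conjectured $\operatorname{reg} I\le e-c+1$ for all nondegenerate varieties [EG]. McCullough and Peeva showed that for singular varieties there is no polynomial bound in $e$ at all [MP].

Toric varieties are one of the main classes for which the growth of regularity has remained open [S2, §4], [CH]. The Eisenbud–Goto bound is known in special cases, including:

- curves [GLP];
- the Cohen–Macaulay case [EG];
- codimension two [PS];
- simplicial varieties of dimension at least three with at most one singular point [A].

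Bounds of order $de$ are known in the simplicial case [HS]. For arbitrary toric ideals, the best bounds were the following.

- Sturmfels proved $\operatorname{reg}I_L\le nce$ [S2, Theorem 4.5], and Peeva and Sturmfels gave $nce/2$ [PS, (7.2)]. Since $c$ can be as large as $e-1$, this is cubic in $e$ even in fixed dimension.
- In terms of $e$ alone, Caviglia and Hilmer recently proved $\operatorname{reg}I_L\le e^e(e-1)$ [CH].

So it was open whether Mumford's linear bound extends to toric varieties, and even whether their regularity is polynomial in the degree. We answer both questions affirmatively.

### Results

**Theorem A.** *Every nondegenerate toric ideal satisfies*
$$\operatorname{reg}I_L\le(d+1)(e-2)+2 .$$

**Theorem B.** *Every nondegenerate toric ideal satisfies*
$$\operatorname{reg}I_L\le 2e^2-5e+4 .$$

The *Gale vectors* of $L$ are the coordinate functions $b_1,\dots,b_n\in L^*=\operatorname{Hom}(L,\mathbb Z)$. A (non-free) *bouquet* is the set of indices of the nonzero Gale vectors on one line. It is *mixed* if both rays of the line occur [PTV].

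Kosta, Thoma and Vladoiu showed that Markov and Gröbner bases depend only on the bouquet ideal and on which bouquets are mixed [KTV]. We apply this principle to regularity. Put
$$\rho=\#\{\text{non-mixed bouquets}\}+2\,\#\{\text{mixed bouquets}\}-c .$$
Then $\rho\le d+1$.

**Theorem C.** *For every $L$ as above, toric or not:*

1. $\operatorname{reg}I_L\le\rho(e-1)+1$.
2. *In a minimal binomial generator of $I_L$, each monomial has degree at most $e$ in the variables of any one bouquet. In particular, every exponent is at most $e$.*

Both bounds in Theorem C are attained when $c=1$.

Now let $A\subset\mathbb Z^d$ be finite, with $A-A$ generating $\mathbb Z^d$. Let $NA$ denote its $N$-fold sumset.

**Corollary D.** *Suppose $e=d!\operatorname{vol}(\operatorname{conv}A)\ge2$ and $N>(d+1)(e-2)$. Then:*

1. *$|NA|$ equals the value at $N$ of Khovanskii's polynomial.*
2. *$NA$ consists exactly of those $x\in N\operatorname{conv}(A)\cap\mathbb Z^d$ such that, for every vertex $a$ of $\operatorname{conv}A$, the point $x-Na$ lies in the monoid generated by $A-a$.*

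The best general thresholds were due to Granville, Smith and Walker [GSW]. For (1), theirs is about $|A|^2$ times the largest normalized volume of a simplex with vertices in $A$. For (2), theirs contains a shape factor that can itself be of order $e$. Corollary D removes both the dependence on $|A|$ and the shape factor. The threshold for (1) can equal $e-d-1$ (see [GSW, §1]), so linear growth in $e$ is optimal.

We do not prove the toric Eisenbud–Goto inequality itself. Theorem A loses a factor of about $d+1$ and does not see the term $-c$.

### Method and credit

Section 2 uses bouquets to reduce the dimension and to bound it in terms of $e$. Section 3 shows that an explicit product of $e$ monomial primes lies in the initial ideal. Section 4 combines this with Hall's marriage theorem to control the holes of the semigroup. Section 5 deduces the vanishing of local cohomology.

The identity in Section 3 comes from a projection onto a hypersurface, as in Mumford's argument. Its degeneration is related to that of toric Chow forms [KSZ] and to Kollár's ideals of Chow equations [K]. The new point is a choice of projection for which no cancellation can occur.

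## 2. Notation and bouquets

Let $\Gamma=\mathbb Z^n/L$. Let $a_i\in\Gamma$ be the image of the unit vector $\varepsilon_i$, and let $S$ be the monoid generated by the $a_i$. Then $R=\Bbbk[S]$, graded by $\deg a_i=1$. The *fiber* of $\beta\in S$ is $\{v\in\mathbb N^n:\sum v_ia_i=\beta\}$.

In statements about convexity or real coefficients, we replace elements of $\Gamma$ by their images in $\Gamma\otimes\mathbb R\cong\mathbb R^r$. Put $C=\operatorname{cone}(a_1,\dots,a_n)$ and $P=\operatorname{conv}(a_1,\dots,a_n)$. For $G\subset[n]$, write $a_G=\{a_i:i\in G\}$.

Call an $r$-set $\tau\subset[n]$ a *basis* if $a_\tau$ spans $\mathbb R^r$. For a basis $\tau$, put
$$m_\tau=[\Gamma:\mathbb Za_\tau]=|\det(b_i)_{i\notin\tau}| .$$
Normalize volume so that $\operatorname{conv}(a_\tau)$ has volume $m_\tau$. It is standard that $P$ then has volume $e$.

For $\omega\in\mathbb R^n$ and a basis $\tau$, let $\ell_\tau$ be the linear form with $\ell_\tau(a_i)=\omega_i$ for $i\in\tau$. Put
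$$\mu^\tau_i=\omega_i-\ell_\tau(a_i).$$
Call $\omega$ *generic* if $\mu_i^\tau\neq0$ for all bases $\tau$ and all $i\notin\tau$. In that case
$$\Delta_\omega=\{\tau:\mu^\tau_i>0\text{ for all }i\notin\tau\}$$
is the set of maximal simplices of a regular triangulation of $P$ [S1, Chapter 8]. Hence $\sum_{\tau\in\Delta_\omega}m_\tau=e$.

Since $\sum_i\omega_ib_i=\sum_{i\notin\tau}\mu_i^\tau b_i$, every generic $w\in L^*\otimes\mathbb R$ satisfies
$$e=\sum_{|\sigma|=c,\ w\in\operatorname{cone}(b_\sigma)}|\det b_\sigma| .\tag{1}$$

The next lemma is a graded form of the invariance principle of [KTV]. Compare also the stable toric ideals of [PTV, §3].

**Lemma 2.1.** *Let $s=\rho+c$ be the number of rays spanned by Gale vectors. Obtain $L'\subset\mathbb Z^s$ from $L$ by dropping the coordinates with $b_i=0$ and adding up the coordinates on each ray. Then $I_L$ and $I_{L'}$ have the same graded Betti numbers and the same multiplicity. Their minimal binomial generators correspond under $L\cong L'$.*

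*Proof.* Let $p_1,\dots,p_s\in L^*$ be the primitive vectors on the rays. For $b_i$ on the $k$-th ray, write $b_i=q_ip_k$, and let $Q_k$ be the sum of these $q_i$. Put $L_0=(p_1,\dots,p_s)(L)$, and grade $\Bbbk[z_1,\dots,z_s]$ by $\deg z_k=Q_k$.

The graded maps
$$z_k\mapsto\prod_{i\text{ on ray }k}x_i^{q_i}\qquad\text{and}\qquad z_k\mapsto y_k^{Q_k}$$
carry the defining binomials of $I_{L_0}$ to those of $I_L$ and $I_{L'}$ respectively. Both maps are flat, because the images of the variables are monomials in disjoint sets of variables.

So a minimal free resolution of $I_{L_0}$ extends to minimal free resolutions of both ideals. The graded Betti numbers and the codimension determine the multiplicity. ∎

Removing one bouquet at a time bounds the dimension. The following statement is in the spirit of the pyramid theorems of Batyrev and Nill; see [N].

**Lemma 2.2.** *If $I_L$ is toric and nondegenerate, and no $b_i$ is zero, then $r\le2e-1$.*

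*Proof.* The polytope $P$ contains $n>r$ distinct lattice points, so $e\ge2$. We use induction on $c$.

Choose a bouquet $B$, and write $b_i=q_ip$ for $i\in B$, with $p$ primitive. Let $k_+$ and $k_-$ be the numbers of positive and negative $q_i$. We may assume $k_+\ge k_-$. Let $Q\ge k_+$ be the sum of the positive $q_i$.

If $c=1$, then $e=Q$ and $r=|B|-1\le2e-1$.

Let $c\ge2$. The lattice $L_1=\ker p\subset\mathbb Z^{[n]\setminus B}$ satisfies the same hypotheses. Its dimension $r_1$ and multiplicity $e_1$ satisfy
$$r=r_1+|B|-1,\qquad r_1\le2e_1-1,\qquad e_1\ge2 .$$

Apply (1) to a generic $w=p+\delta w'$ with $\delta>0$ small. Let $\sigma_1$ be a term of (1) for $L_1$ and $w'|_{L_1}$, and let $q_i>0$. Then $\sigma_1\cup\{i\}$ is a term for $L$ and $w$, with determinant multiplied by $q_i$. Therefore $e\ge Qe_1$. There are three cases.

- If $|B|=1$, then $r=r_1\le2e-1$.
- If $k_+\ge2$, then $r\le2e_1+2k_+-2\le2k_+e_1-2<2e$.
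- Otherwise $B=\{i,j\}$ with $q_i>0>q_j$, and $r=r_1+1$. It suffices to show $e>e_1$.

In the last case, $e>e_1$ follows from $e\ge Qe_1$, applied to $p$ or to $-p$, unless $q_i=-q_j=1$. So assume $q_i=-q_j=1$. Then the Gale vectors outside $B$ sum to zero.

They also span $L^*\otimes\mathbb R$. Otherwise $L$ would contain a nonzero vector supported on $\{i,j\}$, and hence $\varepsilon_i-\varepsilon_j$, contradicting nondegeneracy. So they span positively. Thus (1) has a further positive term disjoint from $B$, and $e>e_1$. ∎

## 3. A Cayley–Hamilton identity with positive coefficients

Fix a generic $\omega\in\mathbb Z^n$. Call $v\in\mathbb N^n$ *minimal* if it minimizes $\omega\cdot v$ on its fiber. Define the monomial ideal
$$J_\omega=\prod_{\tau\in\Delta_\omega}(x_i:i\notin\tau)^{m_\tau}.$$
It is generated in degree $e$.

**Theorem 3.1.** *If $x^v\in J_\omega$, then $v$ is not minimal.*

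*Proof.* The statement does not involve $\Bbbk$, so we work over $\mathbb Q$. Let $O=\mathbb Q[t]_{(t)}$. In the group algebra $\mathbb Q(t)[\Gamma]$, put $X_i=t^{\omega_i}\chi^{a_i}$. Then
$$\mathcal R:=O[X_1,\dots,X_n]=\bigoplus_{\beta\in S}O\,t^{\omega(\beta)}\chi^\beta,$$
where $\omega(\beta)$ is the minimum of $\omega$ on the fiber of $\beta$.

So $\mathcal R_0=\mathcal R/t\mathcal R$ has a $\mathbb Q$-basis indexed by $S$, with the following property.

> $(*)$ In $\mathcal R_0$, the monomial $X^v$ equals the basis element of its fiber if $v$ is minimal, and it is zero otherwise.

Choose coordinates $\xi_1,\dots,\xi_r$ on $\Gamma\otimes\mathbb Q$. Make $\mathcal R$ an algebra over $T=O[Z_1,\dots,Z_r]$ by
$$Z_k\mapsto\sum_i\xi_k(a_i)X_i .$$
For a rational linear form $\ell$, the element $\ell(Z)$ then acts as $\sum_i\ell(a_i)X_i$.

*Step 1: $\mathcal R$ is finite and torsion-free over $T$.*

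Suppose the support of $v$ lies in no simplex of $\Delta_\omega$. For a suitable $N>0$, the fiber of $Nv$ contains a vector $v'$ supported on some $\tau\in\Delta_\omega$. Then
$$\omega\cdot(Nv-v')=N\sum_i\mu_i^\tau v_i>0 ,$$
so $X^v$ is nilpotent in $\mathcal R_0$. It follows that every prime of $\mathcal R_0$ contains one of the ideals
$$\mathfrak p_\tau=(X_i:i\notin\tau),\qquad \tau\in\Delta_\omega .$$

Modulo $\mathfrak p_\tau$, the $Z_k$ span the remaining variables. Hence $\mathcal R_0/(Z)$ is finite-dimensional. By Nakayama's lemma over $O$, applied in each degree, $\mathcal R/(Z)$ vanishes in large degrees. So $\mathcal R$ is finite over $T$.

The ring $\overline{\mathbb Q}(t)[\Gamma]$ is a product of Laurent polynomial rings in $r$ variables. The image of $\mathcal R$ in each factor is a domain, finite over $T$, whose fraction field has transcendence degree $r$ over $\mathbb Q(t)$. So $T$ injects into each factor, and $\mathcal R$ is torsion-free.

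*Step 2: the components of $\mathcal R_0$.*

Fix $\tau\in\Delta_\omega$, and invert the $X_j$ with $j\in\tau$. Since $\Gamma/\mathbb Za_\tau$ is finite, each $\beta\in\Gamma$ can be written as $\sum v_ia_i$ with $v\in\mathbb Z^n$ and $v_i\ge0$ for $i\notin\tau$. For all such $v$ we have $\omega\cdot v\ge\ell_\tau(\beta)$.

Hence every $\Gamma$-graded piece of $\mathcal R[X_\tau^{-1}]$ is free of rank one over $O$. Therefore $\mathcal R_0[X_\tau^{-1}]$ is free of rank $m_\tau$ over $\mathbb Q[X_j^{\pm1}:j\in\tau]$. The other $X_i$ are nilpotent in this ring.

It follows that the $\mathfrak p_\tau$ are exactly the minimal primes of $\mathcal R_0$. Moreover $\mathcal R_0/\mathfrak p_\tau=\mathbb Q[Z]$, and $(\mathcal R_0)_{\mathfrak p_\tau}$ has length $m_\tau$.

*Step 3: the identity.*

We use the weights a second time, now as coefficients. Put
$$h=\sum_i\omega_iX_i .$$
Let $\Phi(Y)$ be the characteristic polynomial of $h$ on $\mathcal R\otimes_T\operatorname{Frac}T$. Since $h$ is integral over the normal domain $T$, we have $\Phi\in T[Y]$. By Cayley–Hamilton and torsion-freeness, $\Phi(h)=0$ in $\mathcal R$.

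The module $\mathcal R\otimes_TT_{(t)}$ is free over the discrete valuation ring $T_{(t)}$. So $\Phi\bmod t$ is the characteristic polynomial of $h$ on
$$\mathcal R_0\otimes_{\mathbb Q[Z]}\mathbb Q(Z)=\prod_{\tau\in\Delta_\omega}(\mathcal R_0)_{\mathfrak p_\tau}.$$
The factor indexed by $\tau$ has length $m_\tau$ and residue field $\mathbb Q(Z)$. The residue of $h$ there is $\ell_\tau(Z)$. Thus
$$\Phi(Y)\equiv\prod_{\tau\in\Delta_\omega}(Y-\ell_\tau(Z))^{m_\tau}\pmod t .$$
Substituting $Y=h$ gives
$$\prod_{\tau\in\Delta_\omega}\Big(\sum_{i\notin\tau}\mu_i^\tau X_i\Big)^{m_\tau}=0\quad\text{in }\mathcal R_0 .\tag{2}$$

*Step 4: positivity.*

Every $\mu_i^\tau$ in (2) is positive. So the expansion of (2) contains every monomial generator of $J_\omega$, each with a positive coefficient. By $(*)$, nonzero terms cannot cancel. Hence every such monomial vanishes in $\mathcal R_0$, and so do all its multiples. ∎

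## 4. Holes of the semigroup

**Proposition 4.1.** *Fix $j\in[n]$, and let $H>0$ be at least the volume of $\operatorname{conv}(a_i:i\ne j)$. There is a generic $\omega\in\mathbb Z^n$ with the following property. Suppose that*
$$\beta\in S\quad\text{and}\quad\beta-\lambda a_j\in C\ \text{ for some real }\lambda>H(1-1/e).$$
*Then $x^v\in J_\omega$ for every $v$ in the fiber of $\beta$ with $v_j=0$. Consequently $\beta-a_j\in S$.*

*Proof.* Take $\omega=\omega'-M\varepsilon_j$, where $\omega'\in\mathbb Z^n$ is generic and $M$ is a large integer. If $j\notin\tau$, then $\mu_j^\tau<0$. So every $\tau\in\Delta_\omega$ contains $j$.

For $\tau\in\Delta_\omega$, let $f_\tau$ be the linear form equal to $1$ at $a_j$ and to $0$ on $a_{\tau\setminus j}$. For $i\neq j$ we have $\mu_i^\tau=Mf_\tau(a_i)+O(1)$. Hence $f_\tau\ge0$ on $C$.

Thus the simplices $\operatorname{conv}(a_{\tau\setminus j})$ lie in the boundary of $P$, and they have disjoint relative interiors. For $i\ne j$, the pyramids over them with apex $a_i$ have disjoint interiors and lie in $\operatorname{conv}(a_k:k\neq j)$. Comparing volumes gives
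$$\sum_{\tau\in\Delta_\omega}m_\tau f_\tau(a_i)\le H\qquad(i\ne j).\tag{3}$$

Let $v$ be in the fiber of $\beta$, with $v_j=0$. Form a bipartite graph with $m_\tau$ copies of each $\tau\in\Delta_\omega$ on one side and $v_i$ copies of each $i$ on the other. Join $\tau$ to $i$ when $i\notin\tau$. A matching that covers the first side shows that $x^v\in J_\omega$.

We check Hall's condition. Let $\emptyset\neq\Delta'\subset\Delta_\omega$, and put
$$m=\sum_{\tau\in\Delta'}m_\tau\le e,\qquad U=\bigcup_{\tau\in\Delta'}([n]\setminus\tau).$$
We have $f_\tau(\beta)\ge\lambda$ for every $\tau\in\Delta_\omega$. Using $v_j=0$ and (3),
$$\lambda m\le\sum_{\tau\in\Delta'}m_\tau f_\tau(\beta)=\sum_{i\in U}v_i\sum_{\tau\in\Delta'}m_\tau f_\tau(a_i)\le H\sum_{i\in U}v_i .$$
So $\sum_{i\in U}v_i>m-m/e\ge m-1$. By integrality, $\sum_{i\in U}v_i\ge m$, as required.

Finally, let $v$ be minimal in the fiber of $\beta$. Theorem 3.1 forces $v_j>0$, so $\beta-a_j\in S$. ∎

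Choose $W\subset[n]$ containing exactly one index for each vertex of $P$. For a real number $\eta\ge0$, consider the following property.

> $(\mathrm{Sat}_\eta)$ Let $j\in W$ and $\gamma\in\Gamma$. Suppose that $\gamma-\lambda a_j\in C$ for some $\lambda>\eta$, and that $\gamma+Na_j\in S$ for some integer $N\ge0$. Then $\gamma\in S$.

**Corollary 4.2.**

1. *If $e\ge2$, then $(\mathrm{Sat}_\eta)$ holds with $\eta=e-2$.*
2. *If $I_L$ is toric and nondegenerate and $e\ge3$, then it holds with $\eta=e-3+1/e$.*

*Proof.* Apply Proposition 4.1 successively to $\gamma+Na_j,\dots,\gamma+a_j$. This gives $(\mathrm{Sat}_\eta)$ with $\eta=H(1-1/e)-1$.

We may always take $H=e$, which gives (1). In case (2) the points $a_i$ are distinct. Deleting a vertex therefore lowers the volume, which is an integer. So we may take $H=e-1$. ∎

## 5. Vanishing of local cohomology

Let $\mathfrak m=(x_1,\dots,x_n)$.

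**Theorem 5.1.** *If $(\mathrm{Sat}_\eta)$ holds, then $H^i_{\mathfrak m}(R)_\beta=0$ for all $i$ and all $\beta\in\Gamma$ with $\deg\beta>r\eta$.*

*Proof.* Consider the augmented cochain complex of the simplex on $W$, with one basis element in degree $|G|$ for each $G\subset W$. If a family $\mathcal U$ of subsets is a difference of two upward closed families, let $K(\mathcal U)$ be the corresponding subquotient complex.

Define the upward closed families
$$\mathcal S=\{G:\beta\in S+\mathbb Za_G\}\ \subset\ \mathcal B=\{G:\beta\in C+\mathbb Ra_G\}.$$
The $x_j$ with $j\in W$ generate an $\mathfrak m$-primary ideal of $R$. Their Čech complex in degree $\beta$ is $K(\mathcal S)$. We must show that this complex is exact.

Call $j\in W$ *available at* $G\in\mathcal B$ if
$$\beta-\lambda a_j\in C+\mathbb Ra_G\quad\text{for some }\lambda>\eta .$$
Call $F\in\mathcal B$ *closed* if it contains every index available at $F$.

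Availability persists when $G$ grows. So repeatedly adjoining available indices to $G$ produces the smallest closed set $\overline G\supset G$. The map $G\mapsto\overline G$ preserves inclusions.

*Step 1: for $G\in\mathcal B$, we have $G\in\mathcal S$ if and only if $\overline G\in\mathcal S$.*

One direction holds because $\mathcal S$ is upward closed. For the other, suppose that $j$ is available at $G$ and that $G\cup\{j\}\in\mathcal S$. For large $N$, the element $\gamma=\beta+N\sum_{i\in G}a_i$ satisfies both $\gamma-\lambda a_j\in C$ and $\gamma+Na_j\in S$. By $(\mathrm{Sat}_\eta)$ we get $\gamma\in S$, so $G\in\mathcal S$. Now iterate.

*Step 2: for closed $F$, the complex of $\mathcal B_F=\{G\in\mathcal B:G\subset F\}$ is exact.*

Put $E=\mathbb Ra_F$ and $\Pi=E\cap(C-\beta)$. This is a nonempty polyhedron, and $\Pi+\operatorname{cone}(a_F)=\Pi$. We claim that
$$\text{every }z\in\Pi\text{ lies in }z_0+\operatorname{cone}(a_F)\text{ for some }z_0\in\Pi\text{ with }\deg z_0<0.\tag{4}$$

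By Carathéodory's theorem, $\beta+z=\sum_{j\in W}\lambda_ja_j$ with all $\lambda_j\ge0$ and at most $r$ of them nonzero. Since $F$ is closed, $\lambda_j\le\eta$ for $j\notin F$. So $z_0=z-\sum_{j\in F}\lambda_ja_j$ lies in $\Pi$ and has degree at most $r\eta-\deg\beta<0$. This proves (4). In particular $E\neq0$, so $F\ne\emptyset$.

Define the polyhedra
$$\Xi=\{\xi\in E^*:\xi\ge1\text{ on }\Pi\},\qquad \Xi_j=\{\xi\in\Xi:\xi(a_j)=0\}\quad(j\in F).$$
A subset $G\subset F$ lies outside $\mathcal B$ exactly when $\Pi\cap\mathbb Ra_G=\emptyset$. By strict separation of polyhedra, this happens exactly when some $\xi\in\Xi$ vanishes on $a_G$.

If $\Xi=\emptyset$, then $\mathcal B_F$ consists of all subsets of $F$, and its complex is exact.

If $\Xi\ne\emptyset$, then the subsets of $F$ outside $\mathcal B$ form the nerve of the $\Xi_j$. Every $\xi\in\Xi$ is nonnegative on $a_F$. Consider the continuous map
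$$\xi\longmapsto\xi'=\xi-\Big(\min_{j\in F}\xi(a_j)\Big)\deg .$$
The form $\xi'$ is nonnegative on $a_F$ and vanishes at some $a_j$. It is at least $\xi$ at points of negative degree. So $\xi'\in\Xi$ by (4).

The map therefore retracts the convex set $\Xi$ onto $\bigcup_j\Xi_j$, and this union is contractible. By the nerve theorem, the nerve is contractible too. Now $K(\mathcal B_F)$ is the kernel of the surjection from the augmented cochain complex of the simplex on $F$ to that of the nerve. Both are exact, so $K(\mathcal B_F)$ is exact.

*Step 3: conclusion.*

For closed $F$, put $\mathcal E_F=\{G\in\mathcal B:\overline G=F\}$. Order the closed sets by a linear extension of inclusion. This filters $K(\mathcal B_F)$, with quotients $K(\mathcal E_{F'})$ for the closed sets $F'\subset F$. By Step 2 and induction on $|F|$, every $K(\mathcal E_F)$ is exact.

By Step 1, $\mathcal S$ is the union of the $\mathcal E_F$ over the closed sets $F\in\mathcal S$. The same filtration shows that $K(\mathcal S)$ is exact. ∎

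## 6. Proofs of the main results

We use the formula
$$\operatorname{reg}I_L=1+\max\{N+i:H^i_{\mathfrak m}(R)_N\ne0\},$$
in which only $i\le r$ occurs.

**Proof of Theorems A and B.** Delete the variables with $b_i=0$. This changes neither the regularity nor $e$. By Lemma 2.2, the new dimension $r$ satisfies
$$r\le\min(d+1,\,2e-1).$$

Nondegeneracy gives $e\ge c+1$. So if $e=2$, the ideal is generated by one quadric, and both bounds hold.

Let $e\ge3$, and take $\eta=e-3+1/e$ as in Corollary 4.2(2). Since $r<2e$, we have $r\eta<r(e-3)+2$. By Theorem 5.1, all local cohomology lies in degrees at most $r(e-3)+1$. Hence
$$\operatorname{reg}I_L\le r(e-2)+2 .$$
The inequality $r\le d+1$ gives Theorem A, and $r\le2e-1$ gives Theorem B. ∎

**Proof of Theorem C.** If $e=1$, then $\Gamma$ is torsion-free and $P$ is a unimodular simplex. So $I_L$ is generated by linear forms, and both claims hold. Assume $e\geq2$.

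(1) By Lemma 2.1, we may replace $L$ by $L'$, for which $r=\rho$. Corollary 4.2(1) and Theorem 5.1 give
$$\operatorname{reg}I_L\le1+\rho(e-2)+\rho=\rho(e-1)+1 .$$

(2) The variables of one bouquet that occur in $x^{u^+}$ all lie on one ray, and the same holds for $x^{u^-}$. Their total degree is a single exponent of the corresponding binomial of $I_{L'}$. By Lemma 2.1, it suffices to bound single exponents.

Suppose a minimal binomial generator of multidegree $\beta$ has an exponent larger than $e$ at $x_j$. Then $\deg\beta>e$ and $\beta-ea_j\in C$. Take $\omega$ from Proposition 4.1, with $H=e$.

Let $x^v$ be a monomial of multidegree $\beta$ with $v_j=0$. It has a divisor of degree $e$ in $J_\omega$. By Theorem 3.1, we can replace this divisor by a monomial of the same multidegree and smaller weight. Since $e<\deg\beta$, this changes $x^v$ by an element of $\mathfrak mI_L$.

The fiber is finite, so after finitely many such steps we reach a monomial divisible by $x_j$. Any two monomials of multidegree $\beta$ that are divisible by $x_j$ also differ by an element of $\mathfrak mI_L$. Thus $(I_L)_\beta\subset\mathfrak mI_L$, a contradiction. ∎

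**Proof of Corollary D.** Take the $a_i$ to be the points $(1,a)\in\mathbb Z^{d+1}$ with $a\in A$. Then $|NA|=\dim_\Bbbk R_N$.

(1) By Corollary 4.2(1) and Theorem 5.1, all local cohomology vanishes in degree $N$. By the Grothendieck–Serre formula, the Hilbert function agrees with the Hilbert polynomial at $N$.

(2) Every element of $NA$ satisfies the stated conditions. Conversely, let $x$ satisfy them, and put $\gamma=(N,x)\in C$. Then for every $j\in W$ we have $\gamma+Ma_j\in S$ for large $M$. By Carathéodory's theorem, $\gamma-\lambda a_j\in C$ for some $j\in W$ and some $\lambda\ge N/(d+1)>e-2$. Corollary 4.2(1) gives $\gamma\in S$, that is, $x\in NA$. ∎
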